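\documentclass[12pt]{amsart}
\title[Local quasiregular maps of carpet Julia sets]{Local quasiregular maps of\\ Sierpi\'nski carpet Julia sets are algebraic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}{Question}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\hC}{\widehat{\C}}
\newcommand{\sub}{\subseteq}
\newcommand{\J}{\mathcal{J}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\co}{\colon}
\newcommand{\hx}{\widehat{\xi}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
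\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{abstract}
We prove that a quasiregular map which is defined on an arbitrarily small domain, and pulls back one Sierpi\'nski carpet Julia set to another, agrees on the Julia set with a branch of a preperiodic algebraic correspondence. This holds for all postcritically finite maps. More generally, it holds for maps without rotation domains whose critical points in the Fatou set have finite orbits, as soon as one of the two carpets has area zero and complementary components with square-summable diameters. The last condition is satisfied in the semi-hyperbolic and Collet--Eckmann cases. As consequences, we classify these carpets up to local quasiconformal equivalence, and we extend the theorems of Merenkov and Shen on globally defined maps to this class.
\end{abstract}

\maketitle

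\section{Introduction}
\noindent By a \emph{Sierpi\'nski carpet}, or a \emph{carpet}, we mean a set $S=\hC\setminus\bigcup_{k\in\N}D_k$ without interior points, where the $D_k$ are Jordan domains with pairwise disjoint closures whose spherical diameters tend to $0$. The curves $\partial D_k$ are the \emph{peripheral circles} of $S$.

M.~Bonk, M.~Lyubich and S.~Merenkov~\cite{BLM} showed that quasisymmetric homeomorphisms between carpet Julia sets of postcritically finite rational maps come from M\"obius transformations. S.~Merenkov and L.~Shen~\cite[Theorem~1.2]{MS} obtained a version for maps of higher degree.

\begin{thm}[\cite{MS}]\label{thm:MS}
Suppose that $f$ and $g$ are postcritically finite and that their Julia sets $\J(f),\J(g)$ are carpets. Every quasiregular map $\xi\co\hC\to\hC$ with $\xi^{-1}(\J(g))=\J(f)$ agrees on $\J(f)$ with a rational map $\hx$. For suitable iterates $F$ of $f$ and $G$ of $g$, and some $l\in\N$, one has
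\begin{equation}\label{eq:global}
G^{n+k}\circ\hx=G^n\circ\hx\circ F^k\quad\text{for all } k\in\N,\ n\ge l.
\end{equation}
\end{thm}

We strengthen this theorem in two directions: $\xi$ will be defined only locally, and the critical points in the Julia sets may have infinite, even recurrent, orbits.

Call a rational map of degree at least 2 \emph{centered} if all its periodic Fatou components are attracting or superattracting basins, and all its critical points in the Fatou set have finite orbits. Call a carpet $S=\hC\setminus\bigcup_k D_k$ \emph{summable} if it has area zero and
$$\sum_{k\in\N}\diam(\beta(D_k))^2<\infty$$
for some quasiconformal homeomorphism $\beta$ of $\hC$, for instance the identity. A carpet Julia set of a centered map is summable whenever the map is postcritically finite, semi-hyperbolic, or Collet--Eckmann; see Proposition~\ref{prop:examples}. Our main result is the following.

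\begin{thm}\label{thm:main1}
Let $f$ and $g$ be centered rational maps whose Julia sets are carpets, at least one of them summable. Let $U\sub\hC$ be a domain and $\xi\co U\to\hC$ a quasiregular map with $\xi^{-1}(\J(g))=\J(f)\cap U$. Then each point of $\J(f)\cap U$ is the center of a disk $N\sub U$ on which there is a unique holomorphic map $\hx\co N\to\hC$ with
$$\hx=\xi\quad\text{on } \J(f)\cap N.$$
The graph of $\hx$ lies in an irreducible algebraic curve in $\hC\times\hC$ that is preperiodic under $f^a\times g^b$ for some $a,b\in\N$.
\end{thm}

\noindent The proof also determines when such a map exists.

\begin{thm}\label{thm:main2}
For $f$ and $g$ as in Theorem~\ref{thm:main1}, the following are equivalent.
\begin{enumerate}
\item[(i)] There are a domain $U$ meeting $\J(f)$ and a quasiregular map $\xi\co U\to\hC$ with $\xi^{-1}(\J(g))=\J(f)\cap U$.
\item[(ii)] The same holds with $\xi$ conformal.
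\item[(iii)] There are $a,b\in\N$ and non-constant rational maps $H,\pi_1,\pi_2$ with $\pi_1\circ H=f^a\circ\pi_1$ and $\pi_2\circ H=g^b\circ\pi_2$.
\end{enumerate}
In this case $\deg(f)^a=\deg(g)^b$.
\end{thm}

\noindent For $U=\hC$ we recover Theorem~\ref{thm:MS}, and the equation of~\cite[Theorem~1.3]{MS}, in the larger class.

\begin{thm}\label{thm:main3}
If $U=\hC$ in Theorem~\ref{thm:main1}, then $\xi$ agrees on $\J(f)$ with a rational map $\hx$ that satisfies~\eqref{eq:global}. If in addition $g=f$ and $\deg(\hx)>1$, then $\J(\hx)=\J(f)$ and $f^k\circ\hx^{\,m}=f^{2k}$ for some $k,m\in\N$.
\end{thm}

For a locally defined $\xi$ and postcritically finite $f,g$, it was shown in~\cite[Proposition~5.1]{MS} that an equation $g^{m'}\circ\xi=g^m\circ\xi\circ f^n$ holds on a piece of $\J(f)$. The passage from this equation to holomorphy in~\cite{BLM,MS} counts degrees on whole periodic peripheral circles, and so needs a global map. Local statements were known when Kleinian groups are involved: Merenkov proved local rigidity for round carpet limit sets of convex-cocompact groups~\cite{Me1}, and showed that these sets are not locally equivalent to postcritically finite carpet Julia sets~\cite{Me2}. R.~Dujardin, C.~Favre and T.~Gauthier~\cite{DFG}, and Z.~Ji and J.~Xie~\cite{JX}, gave criteria for a local map between Julia sets to be algebraic when it is already known to be holomorphic or smooth.

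Beyond the postcritically finite case, the closest result is due to W.~Qiu, F.~Yang and J.~Zeng~\cite[Theorem~1.4]{QYZ}. They treat global homeomorphisms, for maps with finitely many postcritical points in the Fatou set, and require one of the maps to be semi-hyperbolic with no critical orbit accumulating on a peripheral circle. In a different direction, Y.~Gao, L.~Yang and J.~Zeng~\cite{GYZ} extended the theorem of~\cite{BLM} to certain postcritically finite Julia sets that are not carpets.

The proofs in~\cite{BLM,MS,QYZ} map the Julia set onto a round carpet by Bonk's theorem~\cite{Bo} and then use Schottky maps. The hypotheses of Bonk's theorem fail for a semi-hyperbolic map as soon as a critical orbit accumulates on a peripheral circle~\cite[Theorem~1.2]{QYZ}. We use neither tool. They are replaced by an elementary inequality for oscillations of Sobolev functions, together with an induction on scales along a single peripheral circle.

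The paper is organized as follows. Section~\ref{sec:qr} contains preliminaries and the inequality just mentioned. In Section~\ref{sec:model} we unroll a Julia set along a periodic peripheral circle, and in Section~\ref{sec:aut} we study the automorphisms of the resulting tangent sets. Section~\ref{sec:local} is the core of the argument. There we show that $\xi$ is affine on peripheral circles in B\"ottcher coordinates. Section~\ref{sec:alg} turns local conjugacies into algebraic curves, and the three theorems are proved in Section~\ref{sec:main}. Section~\ref{sec:summable} gives sufficient conditions for summability.

\section{Quasiregular maps and carpets}\label{sec:qr}
\noindent A map $\xi\co U\to\hC$ is \emph{$K$-quasiregular} if it is continuous, non-constant, belongs to $W^{1,2}_{\rm loc}$, and satisfies $\|D\xi\|^2\le K\det D\xi$ almost everywhere. If it is also injective, it is \emph{$K$-quasiconformal}. We use the following standard facts; see~\cite{AIM}.

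A quasiregular map is locally a quasiconformal map followed by $z\mapsto z^k$, and it pulls back null sets to null sets. Precomposition with a quasiconformal map preserves $W^{1,2}_{\rm loc}$. Finally, let $h_k\co B(0,R_k)\to\C$ be $K$-quasiconformal with $R_k\to\infty$, and suppose that the images of two given points stay bounded and stay a definite distance apart. Then a subsequence converges locally uniformly to a $K$-quasiconformal homeomorphism of $\C$, and the inverses converge as well.

\begin{lem}\label{lem:nobranch}
Let $S,S'$ be carpets and let $\xi\co U\to\hC$ be quasiregular with $\xi^{-1}(S')=S\cap U$. Let $V$ be a component of $\hC\setminus S$ and $x\in U\cap\partial V$. Then $\xi$ is injective near $x$, and there is a component $W$ of $\hC\setminus S'$ such that $\xi^{-1}(W)$ and $V$ coincide near $x$.
\end{lem}
\begin{proof}
By the Schoenflies theorem, $x$ has arbitrarily small neighborhoods $N$ with $N\cap V$ connected. The set $\xi(N\cap V)$ lies in one component $W$, and $\xi(x)\in\partial W$. If $k$ is the local degree at $x$, then near $x$ the set $\xi^{-1}(W)$ consists of $k$ disjoint sectors. Each lies in a component of $\hC\setminus S$ with $x$ on its boundary, hence in $V$. For small $N$ the connected set $N\cap V$ thus lies in the union of the sectors and meets all of them. So $k=1$.
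\end{proof}

Let $\HH$ be the upper half-plane and let $T$ be a closed set with $\R\sub T\sub\overline\HH$. The components of $\HH\setminus T$ are the \emph{holes} of $T$. A \emph{test function} is a continuous function $u\co\C\to[0,1]$ in $W^{1,2}_{\rm loc}$. Its \emph{energy} is
$$E_T(u)=\sum_D\osc_D(u)^2,\qquad \osc_D(u)=\sup_D u-\inf_D u,$$
where $D$ runs over the holes. Energies of this kind were studied by D.~Ntalampekos~\cite{Nt}. They are related to the transboundary modulus of O.~Schramm~\cite{Sc} and the carpet modulus of~\cite{BM}. The next lemma is a form of the length--area inequality, and it needs no assumption on the shapes of the holes.

\begin{lem}\label{lem:dual}
Suppose that $T$ has area zero. Let $Q\sub\HH$ be a bounded Jordan domain whose boundary is divided into four sides. Let $u$ and $v$ be test functions such that $u$ equals $0$ and $1$, respectively, on one pair of opposite sides, and $v$ equals $0$ and $1$ on the other pair. Then
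$$\sum_D\osc_D(u)\osc_D(v)\ge1.$$
\end{lem}
\begin{proof}
The map $\Phi=(u,v)$ sends the sides of $Q$ into the corresponding sides of the unit square. So it has degree $\pm1$ on $Q$ over the points of $(0,1)^2$. For every continuous $\eta$ with compact support in $(0,1)^2$ we get
$$\int_Q\eta(\Phi)\det D\Phi\,dA=\pm\int\eta\,dA.$$
Indeed, this is the degree formula for fine mollifications of $\Phi$, and these converge to $\Phi$ uniformly on $\overline Q$ and in $W^{1,2}(Q)$. Thus the push-forward under $\Phi$ of the finite signed measure $\det D\Phi\,dA$ on $Q$ equals $\pm$ area on the open square. As $T$ is a null set, the push-forward is carried by $\bigcup_D\Phi(D)$. This union therefore has area at least $1$, while $\Phi(D)$ lies in a rectangle with sides $\osc_D(u)$ and $\osc_D(v)$.
\end{proof}

\section{Half-plane models}\label{sec:model}
\noindent In this section $f$ is centered and $\J(f)$ is a carpet. The Fatou components $V$ admit Riemann maps $\psi_V\co\overline V\to\overline\D$ such that
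\begin{equation}\label{eq:boettcher}
\psi_{f(V)}\circ f=\psi_V^{\,d_V},\qquad d_V=\deg(f|_V).
\end{equation}
This is proved as for postcritically finite maps; see~\cite[Section~3]{BLM} and~\cite[Section~4]{QYZ}. A periodic component carries a B\"ottcher coordinate, since otherwise its cycle would attract an infinite critical orbit. Every other component is preperiodic, and one pulls back inductively, using that $f|_V$ can be branched only over $\psi_{f(V)}^{-1}(0)$. Put
$$\gamma_V(z)=\psi_V^{-1}(e^{-2\pi iz}),\qquad \im z\le0.$$
Then $\gamma_V(\R)=\partial V$ and $f(\gamma_V(z))=\gamma_{f(V)}(d_Vz)$. The same coordinates serve for all iterates of $f$.

The next lemma says that $f$ is expanding along a periodic peripheral circle, whatever the critical orbits in $\J(f)$ do. The proof is a standard use of the external map of~\cite{DH}.

\begin{lem}\label{lem:chart}
Let $V$ be a periodic Fatou component. After $f$ is replaced by an iterate, $f(V)=V$ and the following holds with $d=d_V\ge2$. For some $y_0>0$ the map $\gamma_V$ has a $1$-periodic, locally quasiconformal extension to $\{\im z<y_0\}$ that is injective modulo $\Z$ and satisfies $f(\gamma_V(z))=\gamma_V(dz)$ for $\im z<y_0/d$.
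\end{lem}
\begin{proof}
Assume $f(V)=V$ and let $\Theta\co\hC\setminus\overline V\to\hC\setminus\overline\D$ be conformal. The set $f^{-1}(\overline V)$ is a finite disjoint union of closures of Fatou components. Hence points near $\overline V$ but outside it are mapped outside it. By reflection, $b=\Theta\circ f\circ\Theta^{-1}$ extends holomorphically to a neighborhood of $\partial\D$. It preserves each side of $\partial\D$, so it has no critical point there. On $\partial\D$ it is topologically conjugate to $z^d$, so every cycle in $\partial\D$ has a real multiplier that is at least $1$.

Suppose that a multiplier equals $1$. An attracting petal and the symmetry of $b$ give an open set of points whose orbits stay outside $\overline\D$ and converge to this cycle. The corresponding $f$-orbits avoid $V$, so they lie in the Fatou set by Montel's theorem, and they converge to a cycle in $\partial V$. This is impossible for a centered map.

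By a theorem of R.~Ma\~n\'e~\cite[Theorem~A]{Ma}, a $C^2$ circle map of degree at least 2 that has no critical points and only repelling cycles is expanding. Passing to an iterate, we may assume that $|b'|>1$ on $\partial\D$. For small $\epsilon$, the annulus $A=\{|\log|z||<\epsilon\}$ is then covered with degree $d$ by an annulus $A'\Subset A$ that contains $\partial\D$. Transferring back by $\Theta$ and adding $\overline V$, we obtain a polynomial-like restriction of $f$ of degree $d$ with filled Julia set $\overline V$. It has a fixed point of local degree $d$. The Straightening Theorem~\cite{DH} conjugates it to $z^d$ near $\overline V$ by a quasiconformal map $\chi$ that is conformal on $V$. After a rotation commuting with $z^d$ we have $\chi=\psi_V$ on $\overline V$, and we set $\gamma_V(z)=\chi^{-1}(e^{-2\pi iz})$.
\end{proof}

The conclusion persists under passing to further iterates. In this situation we define the \emph{half-plane model} of $\J(f)$ along $\partial V$, with \emph{multiplier} $d$, by
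$$T=\{z\in\C\co\gamma_V(z/d^n)\in\J(f)\}.$$
Here $n$ is any integer with $\im z<d^ny_0$, and the choice does not matter because $\J(f)$ is completely invariant. The set $T$ is closed, $\R\sub T\sub\overline\HH$, and
\begin{equation}\label{eq:sym}
dT=T,\qquad z\in T\iff z+d^n\in T\quad\text{if } \im z<d^ny_0,\ n\in\Z.
\end{equation}

\begin{lem}\label{lem:model}
{\rm(a)} There is $C>0$ with $\diam D\le C\dist(D,\R)$ for every hole $D$ of $T$.

{\rm(b)} Suppose that $\J(f)$ is summable. Then $T$ has area zero. For every compact subset $L$ of a bounded open set $O\sub\C$, there is a test function of finite energy that equals $1$ on $L$ and is supported in $O$.
\end{lem}
\begin{proof}
Let $r=\min\{1,y_0\}/8$. Only finitely many Fatou components have diameter above a given bound, and those other than $V$ are at positive distance from $\overline V$. By periodicity of $\gamma_V$ there is therefore $y_1\in(0,y_0/2)$ with the following property. If $z$ lies in a hole $D$ and $\im z<y_1$, then $D\sub B(z,r)$, and $\gamma_V$ maps $D$ homeomorphically onto a Fatou component. Any point $z$ of any hole $D$ can be scaled by a power of $d$ into $\{y_1/d\le\im z<y_1\}$. This gives $\diam D\le(2rd/y_1)\im z$ and proves (a).

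In (b), the first claim is clear. Let $\im z_0<y_1$, and let $N\sub B(z_0,r)\cap\{\im z<y_1\}$ be a disk about $z_0$. The map $\gamma_V$ is injective on $B(z_0,2r)$, which contains all holes that meet $N$. Let $\beta$ be as in the definition of summability. Take a Lipschitz function $\lambda\co\hC\to[0,1]$ that is supported in $\beta(\gamma_V(N))$ and equals $1$ near $\beta(\gamma_V(z_0))$. Put $u=\lambda\circ\beta\circ\gamma_V$ on $B(z_0,2r)$ and $u=0$ elsewhere. This is a test function, and
$$E_T(u)\le{\rm Lip}(\lambda)^2\sum_{V'}\diam(\beta(V'))^2<\infty,$$
where $V'$ runs over the Fatou components. By scaling, every point of $\C$ admits such a function, equal to $1$ near the point and with arbitrarily small support. For finitely many of them, $\min\{1,u_1+\dots+u_k\}$ is as required.
\end{proof}

A \emph{tangent set} is a closed set $T'\sub\overline\HH$ which, for every $Y>0$, coincides in $\{\im z\le Y\}$ with some translate $T-j$, $j\in\Z$. The family $\T$ of tangent sets is invariant under integer translations and under $z\mapsto dz$. We write $T_k\to T'$ if, for every $Y$, the sets $T_k$ and $T'$ coincide in $\{\im z\le Y\}$ for all large $k$.

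By~\eqref{eq:sym}, for each $Y$ there are only finitely many sets $T'\cap\{\im z\le Y\}$, $T'\in\T$. So every sequence in $\T$ has a convergent subsequence. By Lemma~\ref{lem:model}(a), the holes that meet $\{\im z\le Y\}$ are determined by the part of $T'$ in $\{\im z\le(1+C)Y+1\}$. Consequently Lemma~\ref{lem:model} holds for all $T'\in\T$ with the same $C$. Moreover, \emph{there are only finitely many possibilities for the collection of holes of $T'$ that meet a given bounded set.}

\section{Automorphisms of tangent sets}\label{sec:aut}
\noindent In this section and the next, $T$ is a half-plane model of a summable Julia set and $d$ is its multiplier. An \emph{automorphism} of $T'\in\T$ is a quasiconformal homeomorphism $h$ of $\C$ with $h(\HH)=\HH$ and $h(T')=T'$. It is increasing on $\R$. It also permutes the holes, so that $E_{T'}(u\circ h)=E_{T'}(u)$ for every test function $u$. Thus the iterates of $h$ preserve the energy even if their dilatations are unbounded. The idea of deducing finite orbits of peripheral circles from a square-summability property comes from~\cite{BM}.

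\begin{lem}\label{lem:hole}
There are $M\in\N$ and, for each $T'\in\T$, a finite non-empty set $\M(T')$ of holes with the following property. If an automorphism $h$ of $T'$ is the identity on $[-2,2]$, then $h^M(D)=D$ for some $D\in\M(T')$. The set $\M(T')$ depends only on the collection of holes that meet $B(0,3)$.
\end{lem}
\begin{proof}
For each of the finitely many such collections, fix test functions $u,v$ of finite energy as follows. The function $u$ equals $1$ on $[1,2]$ and is supported in $B(0,3)\cap\{\operatorname{Re}z>0\}$. The function $v$ equals $1$ on $[-1,1]$ and is supported in $B(0,2)$. Fix also a finite non-empty set $\M$ of holes from the collection such that
$$E_{T'}(u)\sum_{D\notin\M}\osc_D(v)^2\le\frac14.$$
For every $n\ge0$, Lemma~\ref{lem:dual} applies to $u\circ h^n$ and $v$ on $Q=B(0,2)\cap\HH$, the sides being $[-2,-1]$, $[-1,1]$, $[1,2]$ and the semicircle. Together with the Cauchy--Schwarz inequality it gives
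$$1\le\sum_D\osc_{h^n(D)}(u)\osc_D(v)\le\sum_{D\in\M}\osc_{h^n(D)}(u)+\frac12.$$
So $h^n$ sends some $D\in\M$ to an element $D'$ of the finite set
$$\M'=\{D'\co\osc_{D'}(u)\ge1/(2|\M|)\}.$$
Two of the exponents $0\le n\le|\M||\M'|$ give the same pair $(D,D')$. Hence some $D\in\M$ is periodic with period at most $|\M||\M'|$. Let $M$ be the factorial of the largest of these finitely many bounds.
\end{proof}

\begin{lem}\label{lem:identity}
If an automorphism $h$ of $T'\in\T$ has a periodic hole, then $h$ is the identity on $\R$.
\end{lem}
\begin{proof}
We first claim that there is $M_0$ such that, for all $a\in\R$ and $r=d^n$, $n\in\Z$, some test function $w_{a,r}$ equals $1$ on $B(a,r)$, vanishes outside $B(a,5r)$, and has $E_{T'}(w_{a,r})\le M_0$. Only the holes that meet $B(a,5r)$ matter, so we may assume that $T'$ is a translate of $T$. After translating and scaling, we may assume that $T'=T$ and $r=1$. A further integer translation gives $T'=T-j$ and $|a|\le1$. Now take a function that equals $1$ on $B(0,2)$ and is supported in $B(0,3)$. Its energy can be bounded uniformly, because there are only finitely many configurations of holes meeting $B(0,3)$.

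An increasing homeomorphism of $\R$ of finite order is the identity. We may therefore pass to an iterate and assume that $h(D_0)=D_0$ for a hole $D_0$.

Let $a\in\R\cup\{\infty\}$ and $k\in\N$. We construct a test function $u$ with $u=1$ near $a$, $u=0$ on $D_0$, and $E_{T'}(u)\le M_0/k$. For $a\in\R$, choose powers $r_1,\dots,r_k$ of $d$ such that $r_i>5(1+C)r_{i+1}$ and $B(a,5r_1)\cap D_0=\emptyset$. By Lemma~\ref{lem:model}(a), no hole meets two of the annuli $\{r_i\le|z-a|\le5r_i\}$. So on each hole at most one of the functions $w_{a,r_i}$ is non-constant, and their average is the desired $u$. For $a=\infty$, choose the radii with the same separation and with $D_0\sub B(0,r_k)$, and let $1-u$ be the average of the $w_{0,r_i}$.

Suppose now that $h$ is not the identity on $\R$, and let $I$ be a non-degenerate compact interval without fixed points. Then $h^n$ converges uniformly on $I$ to a point $a\in\R\cup\{\infty\}$. Let $Q$ be a trapezoid with bottom side $I$ and with top side in $D_0$. Fix a test function $v$ of finite energy that equals $0$ and $1$ on the two lateral sides. With $u$ as above and $n$ large, $u\circ h^n$ equals $1$ on the bottom side and $0$ on the top side. Lemma~\ref{lem:dual} yields
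$$1\le E_{T'}(u\circ h^n)E_{T'}(v)\le M_0E_{T'}(v)/k.$$
This is false for large $k$.
\end{proof}

\section{Local rigidity along peripheral circles}\label{sec:local}
\noindent Let $T',T''$ be half-plane models or tangent sets. A \emph{local equivalence} from $T'$ to $T''$ is a quasiconformal map $h\co O\to\C$ on an open set $O\sub\C$ such that
$$h^{-1}(T'')=T'\cap O,\qquad h^{-1}(\HH)=\HH\cap O,\qquad h^{-1}(\R)=\R\cap O.$$
If $T'=T''$, we speak of a \emph{local symmetry}. The following proposition takes the place of the uniqueness and stabilization theorems for Schottky maps used in~\cite{BLM,MS}.

\begin{prop}\label{prop:rigid}
Let $O$ be a disk centered at $x\in\R$.

{\rm(a)} If a local symmetry $h\co O\to\C$ of $T$ is the identity on a non-degenerate real interval with endpoint $x$, then it is the identity on a neighborhood of $x$ in $\R$.

{\rm(b)} If $K$-quasiconformal local symmetries $h_k\co O\to\C$ of $T$ converge uniformly to the identity, then there is a neighborhood of $x$ in $\R$ on which $h_k$ is the identity for all large $k$.
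\end{prop}
\begin{proof}
Call a local symmetry $\phi$ of $T'\in\T$ \emph{good} if $|\phi(0)|\le1/4$, $|\phi(1)-1|\le1/4$, and there is $D\in\M(T')$ such that $\phi^M$ is defined on $D$ and $\phi^M(D)=D$.

\emph{Step 1: limits.} Let $T_k\to T'$ in $\T$. Let $\phi_k$ be $K$-quasiconformal local symmetries of $T_k$, defined on disks that exhaust $\C$ and converging locally uniformly to a homeomorphism $\phi$ of $\C$. On each bounded set $T_k$ eventually equals $T'$. Hence both $\phi$ and $\phi^{-1}$ map $T'$ into itself, and $\phi$ is an automorphism of $T'$.

Let $D$ be a hole of $T'$. For large $k$, both $\phi_k(D)$ and $\phi(D)$ are holes of $T_k$, and they intersect. So they are equal, and it follows that $\phi_k^M(D)=\phi^M(D)$ for large $k$. Also $\M(T_k)=\M(T')$ for large $k$. Lemmas~\ref{lem:identity} and~\ref{lem:hole} now give, respectively:
\begin{enumerate}
\item[(A)] if all $\phi_k$ are good, then $\phi$ is the identity on $\R$;
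\item[(B)] if $\phi$ is the identity on $\R$, then $\phi_k$ is good for all large $k$.
\end{enumerate}

\emph{Step 2: passing to the next scale.} For a local symmetry $h$ of $T$ and $n,j\in\Z$, the map
$$h_{n,j}(z)=d^n\,h\Big(\frac{z+j}{d^n}\Big)-j$$
is a local symmetry of $T-j$, and
\begin{equation}\label{eq:zoom}
h_{n+1,dj+i}(z)=d\,h_{n,j}\Big(\frac{z+i}{d}\Big)-i,\qquad i\in\Z.
\end{equation}
We claim that for each $K$ there is $R\ge2$ with the following property. If $h$ is $K$-quasiconformal, and $h_{n,j}$ is good and defined on $B(0,R)$, then $h_{n+1,dj+i}$ is good and defined on $B(0,R)$ for all integers $i$ with $|i|\le d$.

The statement about the domain holds because $R/d+1\le R$. Suppose that the other statement fails for every $R=k\ge2$, and let $\phi_k$ be the corresponding good maps $h_{n,j}$, which are local symmetries of sets $T_k\in\T$. After passing to a subsequence, the offending $i$ is constant and $T_k\to T'$. By the normalization at $0$ and $1$, we may also assume that $\phi_k$ converges to a homeomorphism $\phi$. By (A), $\phi$ is the identity on $\R$. The maps~\eqref{eq:zoom} are local symmetries of $dT_k-i\to dT'-i$. Their limit $d\phi((z+i)/d)-i$ is again the identity on $\R$. By (B) they are good for large $k$, a contradiction.

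\emph{Step 3: iteration.} Suppose that $h_{n,j}$ is good and defined on $B(0,R)$. By induction, $h_{n+m,j'}$ is good whenever $m\ge1$ and $|j'-d^mj|\le d^m$. In particular, $h$ moves the point $j'/d^{n+m}$ by at most $d^{-n-m}/4$. Letting $m\to\infty$, we see that $h$ is the identity on $[(j-1)/d^n,(j+1)/d^n]$.

\emph{Step 4: conclusion.} Let $j_n$ be an integer nearest to $d^nx$. For $j=j_n$, the interval in Step 3 is a neighborhood of $x$ in $\R$.

In (a), a subsequence of $h_{n,j_n}$ converges to an automorphism $\phi$ of a tangent set, and $\phi$ is the identity on a half-line. Lemma~\ref{lem:hole}, applied after an integer translation, shows that $\phi$ has a periodic hole. By Lemma~\ref{lem:identity} it is the identity on $\R$. By (B), $h_{n,j_n}$ is good for arbitrarily large $n$, and Step 3 applies.

In (b), fix $n$ so large that $d^nO-j_n$ contains $B(0,R)$ and the closures of the finitely many holes that occur in the sets $\M(T')$. The maps $(h_k)_{n,j_n}$ tend to the identity on this disk. For large $k$ they therefore preserve each hole in $\M(T-j_n)$ and are good. Again Step 3 applies.
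\end{proof}

The first step in the next proof follows the rescaling scheme of G.~Levin~\cite{Le} and of~\cite{BLM}. The second step replaces the degree count.

\begin{prop}\label{prop:affine}
Let $\widetilde T$ be a half-plane model, with multiplier $\tilde d$, of a Julia set that need not be summable. Let $h$ be a local equivalence from $\widetilde T$ to $T$ whose domain contains a non-empty open interval $I\sub\R$. Then $h(t)=\lambda t+c$ on $I$ with $\lambda,c\in\Q$ and $\lambda>0$. Moreover, $\tilde d^{\,a}=d^{\,b}$ for some $a,b\in\N$.
\end{prop}
\begin{proof}
Let $\Gamma$ be the group of maps $z\mapsto d^nz+s$ with $n\in\Z$, $s\in\Z[1/d]$, and define $\widetilde\Gamma$ in the same way with $\tilde d$. By~\eqref{eq:sym}, each element of $\Gamma$ is a local symmetry of $T$ on some half-plane $\{\im z<y\}$, $y>0$. The same holds for $\widetilde\Gamma$ and $\widetilde T$.

Call a real function on an open interval \emph{induced} if near each point it is the restriction of a local equivalence from $\widetilde T$ to $T$. This property is preserved by precomposition with $\widetilde\Gamma$ and postcomposition with $\Gamma$. Two induced functions on an interval that agree on a non-degenerate subinterval agree everywhere. Indeed, otherwise a maximal interval of agreement has an interior endpoint. If $h_1,h_2$ are local equivalences that represent the two functions there, then $h_1\circ h_2^{-1}$ contradicts Proposition~\ref{prop:rigid}(a). We refer to this as the \emph{identity principle}.

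\emph{Step 1.} Let $A\in\widetilde\Gamma$ be a contraction with fixed point $p\in I$. We show that
\begin{equation}\label{eq:conj}
h\circ A^m=B\circ h\quad\text{on } I,\quad\text{for some } m\in\N,\ B\in\Gamma.
\end{equation}
All the maps $A^k$, $k\in\N$, are local symmetries on one half-plane $\{\im z<y\}$, $y>0$. For large $k$ choose $B_k(z)=d^{m_k}z-j_k$, with $m_k,j_k\in\Z$, so that $h_k=B_k\circ h\circ A^k$ satisfies
$$0\le h_k(p)<1,\qquad 1\le h_k(p+1)-h_k(p)<d.$$
The maps $h_k$ are uniformly quasiconformal and their domains exhaust $\C$. So a subsequence converges to a homeomorphism $h_\infty$ of $\C$, and $h_\infty(p)\in\R$. By~\eqref{eq:sym}, $h_k$ is a local equivalence on the set where $\im z<y$ and $\im h_k(z)<y_0$. Along the subsequence this set contains a fixed disk about $p$.

For consecutive large indices $k<k'$ of the subsequence, the maps $h_{k'}\circ h_k^{-1}$ are thus uniformly quasiconformal local symmetries of $T$ on a fixed disk about $h_\infty(p)$, and they tend to the identity. By Proposition~\ref{prop:rigid}(b), for some $k<k'$ we have $h_{k'}=h_k$ near $p$ in $\R$. This is~\eqref{eq:conj} near $p$, with $m=k'-k$ and $B=B_{k'}^{-1}\circ B_k$. Since $A(I)\sub I$, the identity principle gives it on all of $I$.

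\emph{Step 2.} The fixed points of contractions in $\widetilde\Gamma$ are rational and dense in $\R$. By Step 1 there are contractions $A_1,A_2\in\widetilde\Gamma$ with distinct fixed points $p_1,p_2\in I$, and maps $B_1,B_2\in\Gamma$, such that $h\circ A_i=B_i\circ h$ on $I$. Each $B_i$ is a contraction with fixed point $h(p_i)$, so $h(p_i)\in\Q$. The formulas
$$\alpha=B_1^{-k}\circ h\circ A_1^k\quad\text{on } A_1^{-k}(I),\quad k\in\N,$$
are consistent, and they extend $h|_I$ to an induced function $\alpha$ on $\R$. By the identity principle, $\alpha\circ A_i=B_i\circ\alpha$ on $\R$ for $i=1,2$.

The commutator $[A_1,A_2]$ is a non-trivial translation, since $p_1\ne p_2$. Hence $A_1^k[A_1,A_2]A_1^{-k}$ is a translation by a number $s_k\ne0$, and $s_k\to0$. The corresponding word in $B_1,B_2$ is also a translation. Therefore the closed subgroup
$$\{s\in\R\co\alpha(t+s)-\alpha(t)\text{ does not depend on }t\}$$
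contains all $s_k$, and so equals $\R$. As $\alpha$ is continuous and increasing, it is affine with positive slope. Its coefficients are rational because $p_i$ and $h(p_i)$ are. Finally, $A_1$ and $B_1$ have the same slope, which means that $\tilde d^{\,a}=d^{\,b}$ for some $a,b\in\N$.
\end{proof}

\begin{cor}\label{cor:affine}
Let $f,g,\xi$ be as in Theorem~\ref{thm:main1}, let $V$ be a Fatou component of $f$, and let $x=\gamma_V(t_0)\in U$ with $t_0\in\R$. Then there are a Fatou component $W$ of $g$ and $\lambda,c\in\Q$, $\lambda>0$, such that
$$\xi(\gamma_V(t))=\gamma_W(\lambda t+c)\quad\text{for real $t$ near $t_0$}.$$
If $f(V)=V$ and $g(W)=W$, then $d_V^{\,a}=d_W^{\,b}$ for some $a,b\in\N$.
\end{cor}
\begin{proof}
Take $W$ from Lemma~\ref{lem:nobranch}. Replace $f$ and $g$ by iterates so that $f(V)$ and $g(W)$ are fixed and satisfy the conclusion of Lemma~\ref{lem:chart}. This does not affect the assertions. By Lemma~\ref{lem:nobranch}, applied to $f$, $\xi$ and $g$, the composition
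$$h=\gamma_{g(W)}^{-1}\circ g\circ\xi\circ f^{-1}\circ\gamma_{f(V)}$$
is a local equivalence between half-plane models near $d_Vt_0$. Here $f^{-1}$ is the branch that sends $f(x)$ to $x$. Apply Proposition~\ref{prop:affine} to $h$ if $\J(g)$ is summable, and to $h^{-1}$ if $\J(f)$ is. It remains to recall that $f$ and $g$ act in our coordinates as multiplications by integers.
\end{proof}

\section{Rational maps sharing a local conjugacy}\label{sec:alg}
\noindent Let $x_1$ be a repelling fixed point of a rational map $F$, with multiplier $\mu$. There is a holomorphic map $L\co\C\to\hC$ with $L(0)=x_1$, $L'(0)\ne0$ and $F(L(z))=L(\mu z)$. If $L$ is injective on $\D$, we call $L(\D)$ a \emph{linearization disk}. Such disks can be taken arbitrarily small, and they are also linearization disks for the iterates of $F$.

The following statement is a variant of results of X.~Buff and A.~Epstein~\cite{BE}, H.~Inou~\cite{In}, and Ji and Xie~\cite[Section~2]{JX}. The method is theirs. We include the proof, which is short for carpets.

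\begin{prop}\label{prop:alg}
Let $F$ and $G$ be rational maps with carpet Julia sets. Let $x_1\ne x_2$ be repelling fixed points of $F$, with $x_2$ in a linearization disk $\Delta$ of $x_1$. Suppose that $\varphi\co\Delta\to\hC$ is holomorphic and non-constant, and that $G\circ\varphi=\varphi\circ F$ near $x_1$ and near $x_2$. Then there are non-constant rational maps $H,\pi_1,\pi_2$ such that $\pi_1\circ H=F\circ\pi_1$, $\pi_2\circ H=G\circ\pi_2$, and the curve $(\pi_1,\pi_2)(\hC)$ contains the graph of $\varphi$.
\end{prop}
\begin{proof}
The map $\Lambda=(L,\varphi\circ L)$ on $\D$ satisfies $(F\times G)(\Lambda(z))=\Lambda(\mu z)$ near $0$. This relation extends $\Lambda$ to a holomorphic map $\C\to\hC\times\hC$.

Let $\mathcal X$ be the set of all irreducible germs of analytic curves at points of $\hC\times\hC$. With the normalizations of the germs as charts, each component of $\mathcal X$ is a Riemann surface. The map $F\times G$ induces a holomorphic self-map $H$ of $\mathcal X$, whose fibers have at most $\deg F\cdot\deg G$ points. The coordinates of the base point give holomorphic maps $\pi_1,\pi_2\co\mathcal X\to\hC$ with $\pi_1\circ H=F\circ\pi_1$ and $\pi_2\circ H=G\circ\pi_2$.

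The map $\Lambda$ lifts to $\mathcal X$. The image $X$ of the lift is open and connected, $H(X)=X$, and $\pi_1,\pi_2$ are non-constant on $X$. The surface $X$ contains all germs of the graph of $\varphi$. Those at $x_1$ and $x_2$ are two repelling fixed points of $H$, since $\pi_1$ is a local coordinate there. Being a non-constant holomorphic image of $\C$, the surface $X$ is a torus or a sphere with at most two punctures.

The set $Y=\{w\in X\co\pi_1(w)\in\J(F)\}$ is closed, non-empty, nowhere dense, and completely invariant under $H|_X$. This excludes the torus, on which $H$ would be an expanding affine map with all backward orbits dense. So $X\sub\hC$. By Picard's theorem, $H|_X$ extends to a rational map. Its degree is at least 2, as it has two repelling fixed points.

The set of punctures is backward invariant. Hence each puncture is a superattracting fixed point of $H^2$, and has a disk neighborhood with a coordinate in which $H^2(w)=w^m$, $m\ge2$. In the punctured disk, $Y$ is invariant under multiplication by all roots of unity of order $m^n$, $n\in\N$, and so under all rotations. Suppose that $Y$ meets the punctured disk. Then it contains a point $w$ there near which $\pi_1$ is injective. Every neighborhood of $\pi_1(w)$ contains the closure of a Fatou component of $F$. So every neighborhood of $w$ contains a whole component of $X\setminus Y$, contrary to rotation invariance. Thus $\pi_1$ omits $\J(F)$ near each puncture, and by Picard's theorem it extends to a rational map. The same argument applies to $\pi_2$.
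\end{proof}

\section{Proofs of Theorems~\ref{thm:main1}, \ref{thm:main2} and~\ref{thm:main3}}\label{sec:main}

\subsection{Proof of Theorem~\ref{thm:main1}}
\emph{Step 1: extension to Fatou components.} Let $V$ be a Fatou component of $f$ with $\overline V\sub U$. Then $\xi$ maps $V$ properly onto a Fatou component $W$ of $g$, with some degree $k$. By Corollary~\ref{cor:affine}, a lift of $\xi\co\partial V\to\partial W$ under $\gamma_V$ and $\gamma_W$ is locally affine on $\R$. It therefore has the form $kt+c$. The map
\begin{equation}\label{eq:ext}
\hx=\psi_W^{-1}\big(e^{-2\pi ic}\,\psi_V^{\,k}\big)
\end{equation}
is continuous on $\overline V$, holomorphic and of degree $k$ on $V$, and equal to $\xi$ on $\partial V$.

Now fix $x\in\J(f)\cap U$. We may assume that $x$ and $\xi(x)$ are finite. Choose a disk $N_1\Subset U$ about $x$ with $\xi(\overline{N_1})\sub\C$. If the disk $N\sub N_1$ about $x$ is small enough, then all Fatou components that meet $N$ have closures in $N_1$, except possibly one component $V_0$ with $x\in\partial V_0$. On the former we define $\hx$ by~\eqref{eq:ext}. On $\overline{V_0}\cap N$ we put $\hx(\gamma_{V_0}(z))=\gamma_{W}(\lambda z+c)$, with $W,\lambda,c$ from Corollary~\ref{cor:affine} and $z$ near $t_0$. For small $N$ this map is injective and bounded, and it equals $\xi$ on $\partial V_0\cap N$. Finally, we put $\hx=\xi$ on $\J(f)\cap N$.

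\emph{Step 2: holomorphy.} For each Fatou component $V$ that meets $N$, let $w_V=\hx-\xi$ on $V\cap N$ and $w_V=0$ on $N\setminus V$. This function is continuous. For $V\ne V_0$ we have
\begin{equation}\label{eq:energy}
\int_V|\hx'|^2\,dA=k\area(W)=\int_V\det D\xi\,dA.
\end{equation}
On $V_0\cap N$ the Dirichlet integral of $\hx$ is finite as well, since $\hx$ is injective and bounded there. So $w_V\in W^{1,2}(V\cap N)$ in all cases. It follows that $w_V\in W^{1,2}(N)$, with gradient zero almost everywhere outside $V$. To see this, approximate the real and imaginary parts $w$ of $w_V$ by $(w-\epsilon)^+-(w+\epsilon)^-$, which vanish near $N\setminus V$.

The components $V$ are disjoint, and the right-hand sides of~\eqref{eq:energy} have sum at most $\int_{N_1}\det D\xi\,dA<\infty$. Moreover, $|w_V|\le\diam\xi(V)$ for $V\ne V_0$, and these diameters tend to $0$. Hence $\sum_Vw_V$ converges both uniformly and in $W^{1,2}(N)$. Thus $\hx=\xi+\sum_Vw_V$ is continuous and belongs to $W^{1,2}(N)$. It is holomorphic off the set $\J(f)\cap N=\xi^{-1}(\J(g))\cap N$, which has area zero whichever Julia set is summable. By Weyl's lemma, $\hx$ is holomorphic on $N$. It is unique because $\J(f)$ has no isolated points. By construction, $\hx^{-1}(\J(g))=\J(f)\cap N$.

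\emph{Step 3: two local conjugacies.} Choose a point $x'\in N$ on a peripheral circle. Replace $f$ and $g$ by iterates so that $f(x')\in\partial V$ and $g(\hx(x'))\in\partial W$, where $V$ and $W$ are fixed Fatou components that satisfy the conclusion of Lemma~\ref{lem:chart}. On a small disk $N_0$ about $f(x')$, let $\varphi_0=g\circ\hx\circ f^{-1}$, where $f^{-1}$ sends $f(x')$ to $x'$. By Corollary~\ref{cor:affine}, there is an open interval $I$ with $\gamma_V(I)\sub N_0$ such that
$$\varphi_0(\gamma_V(t))=\gamma_W(\lambda t+c)\quad\text{for } t\in I,$$
where $\lambda,c\in\Q$. Moreover, $d_V^{\,a}=d_W^{\,b}$ for some $a,b\in\N$.

Choose a rational $p_1\in I$ for which $x_1=\gamma_V(p_1)$ is periodic. Periodic points on $\partial V$ are repelling by Lemma~\ref{lem:chart}. Let $\Delta\sub N_0$ be a linearization disk of $x_1$, and choose a rational $p_2\in I$ for which $x_2=\gamma_V(p_2)$ is periodic and lies in $\Delta\setminus\{x_1\}$. The numbers $\lambda p_i+c$ are rational, so the points $\varphi_0(x_i)$ are preperiodic under $g$. Choose $l\in\N$ so that $\varphi=g^l\circ\varphi_0$ sends $x_1$ and $x_2$ to periodic points. After multiplying $a$ and $b$ by a common factor, $F=f^a$ fixes both $x_i$ and $G=g^b$ fixes both $\varphi(x_i)$.

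For small real $s$ we can write $\varphi(\gamma_V(p_i+s))=\gamma_W(q_i+\lambda's)$. Then
$$G\circ\varphi(\gamma_V(p_i+s))=\gamma_W(q_i+d_W^{\,b}\lambda's)=\gamma_W(q_i+\lambda'd_V^{\,a}s)=\varphi\circ F(\gamma_V(p_i+s)).$$
By the identity theorem,
\begin{equation}\label{eq:local}
G\circ\varphi=\varphi\circ F\quad\text{near $x_1$ and near $x_2$}.
\end{equation}

\emph{Step 4: the curve.} Proposition~\ref{prop:alg} gives an algebraic curve $Z_0=(\pi_1,\pi_2)(\hC)$ that is invariant under $F\times G$ and contains the graph of $\varphi|_\Delta$. The algebraic curve $Z_1=(f\times g^{l+1})^{-1}(Z_0)$ contains an open piece of the graph of $\hx$. By analytic continuation, one irreducible component $Z$ of $Z_1$ contains the whole graph. Since $F\times G$ commutes with $f\times g^{l+1}$, it maps $Z_1$ into itself. It therefore acts on the finite set of irreducible components of $Z_1$, and $Z$ is preperiodic.
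\qed

\subsection{Proof of Theorem~\ref{thm:main2}}
Clearly (ii) implies (i), and Step 4 above shows that (i) implies (iii). Assume (iii). Comparing degrees gives $\deg(f)^a=\deg(H)=\deg(g)^b$. The complement of $\pi_1^{-1}(\J(f))$ is open and $H$-invariant, so it lies in the Fatou set of $H$ by Montel's theorem. Conversely, $\pi_1$ is open, so equicontinuity of the maps $H^n$ at $z$ implies equicontinuity of the maps $f^{an}$ at $\pi_1(z)$. Hence $\J(H)=\pi_1^{-1}(\J(f))$, and likewise $\J(H)=\pi_2^{-1}(\J(g))$. A branch of $\pi_2\circ\pi_1^{-1}$ through a point of $\J(H)$ that is critical for neither $\pi_1$ nor $\pi_2$ gives (ii).
\qed

\subsection{Proof of Theorem~\ref{thm:main3}}
When $U=\hC$, formula~\eqref{eq:ext} defines $\hx$ on every Fatou component. By Step 2 the resulting map is holomorphic on $\hC$, that is, rational. In Step 3 we may now start from a periodic component $V$ and take $\varphi_0=g\circ\hx$. Then~\eqref{eq:local} is an identity between rational maps, namely $G\circ g^{l+1}\circ\hx=g^{l+1}\circ\hx\circ F$. Composing with a further iterate of $g$ and renaming $l$, we get $G^{l+1}\circ\hx=G^l\circ\hx\circ F$. This yields~\eqref{eq:global} by induction.

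For the last assertion we argue as in~\cite[Section~7]{MS}. If $g=f$, then $G=F$ by comparing degrees, so $F^l\circ\hx$ commutes with $F$. These two maps therefore share the measure of maximal entropy $\mu$ of $f$. From $(F^l)^*\mu=\deg(F^l)\,\mu$ and $(F^l\circ\hx)^*\mu=\deg(F^l\circ\hx)\,\mu$ we get $\hx^*\mu=\deg(\hx)\,\mu$. A non-atomic probability measure with this property is the measure of maximal entropy of $\hx$; see~\cite{Ly}. In particular, $\J(\hx)=\J(f)$. If two rational maps $f_1,f_2$ share this measure and are not conjugate to power, Chebyshev or Latt\`es maps, then $f_1^k\circ f_2^m=f_1^{2k}$ for some $k,m\in\N$; see~\cite{LP,Ye} and~\cite[Theorem~6.2]{MS}. The exceptional maps do not have carpet Julia sets, so this applies to $f$ and $\hx$.
\qed

\bigskip

We add some remarks on the scope of these theorems. A branch of $f^{-1}$ shows that $\hx$ in Theorem~\ref{thm:main1} need not be rational. The condition on critical points in the Fatou set cannot be dropped, since hyperbolic maps have non-trivial quasiconformal deformations~\cite[Section~1.1]{BLM}. The carpet condition cannot be dropped either, by~\cite[Section~8]{MS}.

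Theorem~\ref{thm:main2} nevertheless applies indirectly to all hyperbolic maps with carpet Julia sets. By C.~McMullen~\cite{Mc}, the connected Julia set of a hyperbolic map is carried by a quasiconformal homeomorphism of $\hC$ onto the Julia set of a postcritically finite map of the same degree. So two hyperbolic carpet Julia sets are locally quasiconformally equivalent exactly when these postcritically finite maps satisfy (iii). In particular, the degrees must have a common power. For example, the Julia set of $z^2-1/(16z^2)$ is not locally equivalent to the carpet Julia set of any hyperbolic map of degree $6$.

\section{Summable Julia sets}\label{sec:summable}
\noindent Let $f$ be centered with carpet Julia set. Let $P$ be the union of the sets $\{|\psi_V|\le1/4\}$ over the periodic Fatou components $V$. Denote by $\tau(z)$ the least $n\ge0$ with $f^n(z)\in P$, so that $\tau=\infty$ exactly on $\J(f)$.

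\begin{lem}\label{lem:tau}
If $\tau^p$ is integrable on the sphere for some $p>1$, then $\J(f)$ is summable.
\end{lem}
\begin{proof}
Clearly $\J(f)$ has area zero. Put $\infty$ in a Fatou component and disregard that component, so that we may use the Euclidean metric. For $k\ge0$ let $R_k=\{1-2^{1-k}<|\zeta|<1-2^{-k-2}\}$. Each point lies in at most three of these sets. For a Fatou component $V$, put $a_k=\area(\psi_V^{-1}(R_k))$. If $1-2^{-k}\le|\zeta|\le1-2^{-k-1}$, then $B(\zeta,2^{-k-2})\sub R_k$, and the mean value inequality gives $|(\psi_V^{-1})'(\zeta)|\le2^{k+2}a_k^{1/2}$. Integrating along radii, we get $\diam V\le4\sum_ka_k^{1/2}$.

Suppose that $|\psi_V(z)|\ge1-2^{-k}$ with $k\ge1$. By~\eqref{eq:boettcher} and the inequality $(1-2^{-k})^{2^k}\ge1/4$, we have $\deg(f)^{\tau(z)}\ge2^k$. So $1+k\le C_1(1+\tau)$ on $\psi_V^{-1}(R_k)$. By the Cauchy--Schwarz inequality,
$$\diam(V)^2\le C_2\sum_k(1+k)^pa_k\le C_3\int_V(1+\tau)^p\,dA,$$
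with constants independent of $V$. Now sum over $V$.
\end{proof}

Recall that a map without parabolic cycles is \emph{semi-hyperbolic} if no critical point in its Julia set is recurrent. This includes all postcritically finite maps. It is \emph{Collet--Eckmann} if $|(f^n)'(f(c))|$ grows exponentially for each critical point $c\in\J(f)$ whose forward orbit meets no other critical point.

\begin{prop}\label{prop:examples}
Let $f$ be centered with carpet Julia set. Then $\J(f)$ is summable in each of the following cases:
\begin{enumerate}
\item[(a)] $f$ is semi-hyperbolic;
\item[(b)] $\J(f)$ has area zero and no critical orbit accumulates on a peripheral circle;
\item[(c)] $f$ is Collet--Eckmann.
\end{enumerate}
\end{prop}
\begin{proof}
In (a) the Julia set has area zero by~\cite{Ur}. In (a) and (b) the peripheral circles are uniform quasicircles by~\cite[Theorems~1.1 and~1.2]{QYZ}. Hence $\diam(V)^2\le C\area(V)$ for all Fatou components $V$, and summability follows.

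In (c), the upper Minkowski dimension of $\J(f)$ is less than $2$ by~\cite{PR}. By~\cite{PRS} there are $r,C>0$ and $\theta<1$ such that all components of $f^{-n}(B(x,r))$, $x\in\J(f)$, have diameter at most $C\theta^n$. Outside the $r$-neighborhood of $\J(f)$ the function $\tau$ is bounded, say by $n_0$. If $\tau(z)>n+n_0$, then $f^n(z)$ lies in that neighborhood, and so $\dist(z,\J(f))\le C\theta^n$. The area of $\{\tau>n\}$ therefore decays exponentially, and Lemma~\ref{lem:tau} applies.
\end{proof}

Our method does not treat carpets of positive area. For carpets of area zero, we do not know whether the condition on diameters is a real restriction.

\begin{question}
If a centered rational map has a carpet Julia set of area zero, must this carpet be summable?
\end{question}

\end{document}
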